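\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{supp}}

\title[Finite descriptions of disintegrated groups]{Finite descriptions of
disintegrated groups, the isomorphism problem over a pure set and the stable
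case of Thomas's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A structure interpreted in a countable pure set is usually infinite, but it is
specified by finitely many formulas. Klin, Lasota, Ochremiak and Toru\'nczyk
asked whether an algorithm can tell if two such structures are isomorphic. In
1991, Thomas conjectured that a countable structure which is homogeneous in a
finite relational language has only finitely many reducts.

We show that the automorphism group of an $\omega$-categorical, $\omega$-stable
structure interpreting no infinite group is determined by a finite amount of
information, in a way that is robust and can be checked.

It follows that the isomorphism problem is decidable, and that Thomas's
conjecture holds for all stable structures.

The proof carries over to these groups the method of nested blocks and towers by
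which Falque and Thi\'ery classified the groups of polynomial profile.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{A decision problem and a conjecture of Thomas}

Fix a countably infinite set $\A$ of \textbf{atoms}. A set or relation is
\textbf{definable} if it is given by a first-order interpretation in $(\A,=)$,
with finitely many parameters. A \textbf{definable structure} is a definable
set with finitely many definable relations. The graph whose vertices are the
pairs of atoms, two pairs being adjacent when they are disjoint, is a typical
example. These objects are the orbit-finite structures of the theory of
computation with atoms; see~\cite{Boj} for an introduction.

Since a definable structure is specified by formulas, it can be the input of an
algorithm. The decidability of many variants of the homomorphism problem was
determined in~\cite{KLOT}, where the following was left open.

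\begin{question}[Klin, Lasota, Ochremiak and Toru\'nczyk~\cite{KLOT}]
\label{question.iso}
Is it decidable whether two definable structures are isomorphic?
\end{question}

The existence of a \emph{definable} isomorphism is decidable~\cite{KKLOT}. This
does not answer the question: the pure sets $\A$ and $\A^2$ are isomorphic, and
no bijection between them is definable. The difficulty is that a definable
structure may have far more automorphisms than those induced by $\Sym(\A)$. One
thus has to control the closed groups lying above a given oligomorphic group.

These groups are the subject of an older problem. The closed supergroups of the
automorphism group of an $\omega$-categorical structure correspond to its
first-order \textbf{reducts}, which we always count up to interdefinability.

\begin{conjecture}[Thomas~\cite{Tho}]
\label{conjecture.thomas}
A countable structure which is homogeneous in a finite relational language has
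finitely many reducts.
\end{conjecture}

The reducts of many individual structures have been listed. Simon proved the
conjecture for primitive NIP structures of rank one~\cite{Sim}. Bodor proved it
for monadically stable structures~\cite{Bod24}, and then for structures whose
profile (the number of orbits on $n$-subsets) stays below $2^n/p(n)$ for every
polynomial $p$~\cite{Bod25}. Among stable structures, Bodor's theorems cover
those of subexponential profile. This leaves out even the graph above, whose
reducts are treated in~\cite{BB}.

\subsection{Main results}

We answer Question~\ref{question.iso} positively.

\begin{theorem}
\label{theorem.iso}
There is an algorithm which decides whether two given definable structures are
isomorphic.
\end{theorem}

As a consequence, one can compute the orbits of the automorphism group of a
definable structure, and decide whether a relation is first-order definable in
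it (Corollary~\ref{corollary.definability}).

The same analysis settles the stable case of
Conjecture~\ref{conjecture.thomas}, in a stronger form.

\begin{theorem}
\label{theorem.thomas}
A countable $\omega$-categorical, $\omega$-stable structure which interprets no
infinite group has finitely many reducts. This applies to every stable structure
which is homogeneous in a finite relational language, and to every structure
interpretable in one.
\end{theorem}

The hypothesis on groups is the exact dividing line among $\omega$-categorical,
$\omega$-stable structures (Corollary~\ref{corollary.sharp}).

\subsection{Connections with polynomial profiles and with model theory}

Our method comes from the classification of the closed groups of polynomial
profile by Falque and Thi\'ery~\cite{FT}. They cut the domain into infinite
blocks of finite blocks, and show that the infinite symmetric actions are either
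independent or fully synchronized. They then study the \emph{tower}
$H_0,H_1,\dots$, where $H_i$ is the group induced on a finite block once $i$
other blocks have been fixed pointwise. A commutator with a lifted transposition
shows that $H_1=H_2=\cdots$, so that the group is described by finite data.

In our setting there may be any finite number of layers, and the finite blocks
are indexed by tuples of atoms. Proposition~\ref{proposition.tower} is the
corresponding form of their stabilization argument, and Lemma~\ref{lemma.ladder}
adapts their lifting of transpositions. For abelian kernels, iterated
differences of this kind are familiar from the study of permutation
modules~\cite{CE,BKM}.

The layers are supplied by the coordinatization theorem of Cherlin, Harrington
and Lachlan~\cite{CHL}. Decompositions of this type are classical, and we claim
no novelty for Proposition~\ref{proposition.nested}; see Lachlan~\cite{Lac} and
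Hrushovski~\cite{Hru}. The closest earlier finiteness results are the theorems
on finite languages and quasi-finite axiomatizability of Ahlbrandt and
Ziegler~\cite{AZ}, Hrushovski~\cite{Hru}, and Cherlin and Hrushovski~\cite{CH};
the last of these also contains effectivity results. We do not use them, and we
know of no earlier derivation of Theorem~\ref{theorem.iso} from them. They hold
for vector spaces as well, where Theorem~\ref{theorem.thomas} fails. What is
needed for that theorem is a bound which is uniform over all the groups above a
given one, and this is what the towers provide.

\subsection{Structure of the paper}

Section~\ref{section.preliminaries} collects the results we quote. In
Section~\ref{section.nested} we decompose a group into finite and free layers,
and equip it with a notion of support. Section~\ref{section.single} treats a
single finite layer and contains the main technical argument.
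Section~\ref{section.general} assembles the layers. The two theorems are deduced
in Section~\ref{section.resolution}.

\subsection{Perspectives}

Our algorithm runs two searches in parallel, and we obtain no bound on its
complexity. We also do not treat structures interpreted in $(\mathbb{Q},<)$.
These need not be stable, and there are no transpositions of atoms to use.

\section{Preliminaries}
\label{section.preliminaries}

\subsection{Sorts}

Permutation groups act on countable sets and carry the topology of pointwise
convergence. We write $G_{(F)}$ for the pointwise stabilizer of a set $F$, and
$G^Y$ for the group induced on an invariant set $Y$. Maps are composed from
right to left.

A \textbf{sort} of $G$ is a $G$-set with finitely many orbits and open point
stabilizers. Assume that $G\le\Sym(X)$ is closed and oligomorphic. Each orbit in
a sort is then the quotient of an orbit on some $X^n$ by an invariant
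equivalence relation. Thus sorts are the imaginary sorts of model theory. The
group $G$ is oligomorphic on each of them, and they remain sorts for any open or
oligomorphic subgroup. An open subgroup $H$ has finitely many double cosets, and
therefore finitely many overgroups. Any sort $D$ of $H$ embeds in the induced
sort $G\times_H D$ of $G$, which is a union of copies of $D$ indexed by $G/H$.

\subsection{Synchronization of symmetric groups}

Let $D$ be countably infinite. By the Schreier--Ulam theorems
(see~\cite[Chapter~8]{DM}), all automorphisms of $\Sym(D)$ are inner, and it has
exactly four normal subgroups: the trivial group, the finitary alternating group
$\Alt(D)$, the finitary symmetric group, and itself. In particular it has no
proper subgroup of finite index, and no proper nontrivial closed normal
subgroup.

\begin{lemma}
\label{lemma.synchro}
Let a group $N$ act on countably infinite sets $D_z$, inducing $\Sym(D_z)$ on
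each. Call two of these sets \textbf{synchronized} if the two actions have the
same kernel.
\begin{enumerate}
\item Two synchronized sets are related by an $N$-equivariant bijection, which
matches the points having the same stabilizer.
\item If no two of the sets are synchronized, then $N$ induces a dense subgroup
of $\prod_z\Sym(D_z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item holds because automorphisms are inner. For the second, take
distinct indices $z_0,\dots,z_n$, with kernels $N_0,\dots,N_n$. For $i>0$ we
have $N_i\not\le N_0$: otherwise $\Sym(D_{z_0})$ would be a proper quotient of
$\Sym(D_{z_i})$, and would have fewer than four normal subgroups. Hence $N_i$
induces at least $\Alt(D_{z_0})$. This group is perfect, and the intersection of
two normal subgroups contains their commutator. So $N_1\cap\dots\cap N_n$ also
induces at least $\Alt(D_{z_0})$, and density follows.
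\end{proof}

\subsection{Disintegrated groups}

\begin{definition}
A permutation group is \textbf{disintegrated} if it is the automorphism group of
a countable $\omega$-categorical, $\omega$-stable structure which interprets no
infinite group, even with parameters.
\end{definition}

Closed supergroups and open subgroups of a disintegrated group are
disintegrated.

\begin{example}
\label{example.homogeneous}
Let $\bA$ be stable and homogeneous in a finite relational language. By
quantifier elimination it is $\omega$-categorical and $\omega$-stable, and by a
theorem of Macpherson~\cite{Mac} it interprets no infinite group. Hence $\bA$,
and every structure interpretable in it, has a disintegrated automorphism group.
Taking $\bA=(\A,=)$, this includes all definable structures.
\end{example}

Stability enters only through the next two facts.

\begin{fact}[Stable embeddedness]
\label{fact.embedded}
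Let $M$ be a sort of a disintegrated group $G$. Then $G^M$ is closed in
$\Sym(M)$, and the map $G\to G^M$ is open. Consequently, for each finite subset
$F$ of any sort, there is a finite $U\subseteq M$ such that every element of
$G_{(U)}$ agrees on $F$ with an element of $G_{(M)}$.
\end{fact}

This is standard. The type of a finite tuple over $M$ is determined by a formula
of least Morley rank and degree, hence by its restriction to a finite subset of
$M$. A back-and-forth argument then extends every element of the closure of
$G^M$ to an element of $G$. Openness is the open mapping theorem for Polish
groups. For the last sentence, choose $U$ so that the image of $G_{(F)}$
contains that of $G_{(U)}$.

\begin{fact}[Cherlin, Harrington and Lachlan~\cite{CHL}]
\label{fact.CHL}
Let $G$ be disintegrated, and let $x$ be a point of a sort, with infinite orbit.
There are an open subgroup $H$ of finite index in $G$, an infinite sort $D$ of
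$H$ with $H^D=\Sym(D)$, and a point $w\in D$ whose $H_x$-orbit is finite.
\end{fact}

Indeed, the coordinatization theorem of~\cite{CHL} gives an imaginary $w$ of
Morley rank one which is algebraic over $x$. Pass to the strongly minimal
component of its orbit that contains $w$, let $H$ be the stabilizer of this
component, and divide by interalgebraicity. The result is a strictly minimal set
$D$. By the Cherlin--Zilber theorem (see~\cite{CHL}), $D$ is either
indiscernible, or an affine or projective space over a finite field. The latter
spaces interpret an infinite group. So $H^D$ is dense in $\Sym(D)$, and it is
closed by Fact~\ref{fact.embedded}.

\begin{lemma}
\label{lemma.twotransitive}
If a disintegrated group $G$ is $2$-transitive on an infinite sort $Y$, then
$G^Y=\Sym(Y)$.
\end{lemma}

\begin{proof}
Take $x\in Y$, and $H,D,w$ as in Fact~\ref{fact.CHL}. In the transitive infinite
sort $\Omega=G\times_HD$, the set $c(x)=G_xw$ is finite. Put $c(gx)=g\,c(x)$. By
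Neumann's separation lemma, some translate of $c(x)$ is disjoint from it. By
$2$-transitivity, the sets $c(y)$ for $y\in Y$ are then pairwise disjoint. They
cover $\Omega$, so we get an equivariant map $\Omega\to Y$ with finite fibers.
It is injective on $D$, because $H$ is primitive on $D$. The normal core of $H$
has finitely many orbits on the infinite primitive set $Y$, so it is transitive.
Hence $D$ maps onto $Y$, and $H^Y=\Sym(Y)$.
\end{proof}

\section{Nested systems}
\label{section.nested}

Let $G\le\Sym(X)$ be disintegrated. We first build $X$ from the empty set by
adding layers of two simple kinds. We then use this decomposition to find,
inside $G$, a group which behaves like the symmetric group of the atoms.

\subsection{Finite and free layers}

\begin{definition}
Let $M$ and $Y$ be sorts, and let $K$ be the group induced on $Y$ by $G_{(M)}$.
We say that $Y$ is a \textbf{finite layer} over $M$ if the orbits of $K$ are
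finite. It is a \textbf{free layer} if there is an equivariant surjection $\pi$
from $Y$ onto an invariant subset $Z$ of $M$, with infinite fibers called
\textbf{cells}, such that $K=\prod_{z\in Z}\Sym(\pi^{-1}(z))$. In both cases $K$
is the \textbf{kernel} of the layer.

A \textbf{nested system} for $G$ is a sequence of sorts $Y_1,\dots,Y_h=X$ in
which each $Y_\mu$ is a finite or free layer over
$M_{\mu-1}=Y_1\sqcup\dots\sqcup Y_{\mu-1}$.
\end{definition}

The group $K$ is always closed, by Fact~\ref{fact.embedded} applied to
$M\sqcup Y$.

\begin{proposition}
\label{proposition.nested}
Every disintegrated group has a nested system.
\end{proposition}

\begin{proof}
Suppose that some layers have been built, with union $M$, and put $N=G_{(M)}$.
If the orbits of $N$ on $X$ are finite, we add $X$ as a last layer. Otherwise,
take $x\in X$ with $Nx$ infinite. We add two layers which make this orbit split.
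As $X$ has finitely many $G$-invariant partitions, the process will stop.

Apply Fact~\ref{fact.CHL} to the open subgroup $NG_x$ and to $x$. This gives
$H$, $D$ and $w$; let $b$ be the index of $H$ in $NG_x$. The orbits of $N$ on
the sort $I=G/H$ have size at most $b$. Put $N_1=G_{(M\sqcup I)}$. Then
$N_1\le H$, and $n^{b!}\in N_1$ for all $n\in N$.

We claim that $N_1$ induces $\Sym(D)$. The group $N\cap H$ has finitely many
orbits on $Nx$, and $H$ permutes them. So $(N\cap H)H_x$ has finite index in
$H$, and is transitive on $D$. Since $H_xw$ is finite, $N\cap H$ acts
nontrivially on $D$. It therefore induces at least $\Alt(D)$, which has elements
of order larger than $b!$. Thus $N_1^D$ is a nontrivial normal subgroup of
$\Sym(D)$. It is closed by Fact~\ref{fact.embedded} applied to $H$, which proves
the claim.

By conjugation, $N_1$ induces the symmetric group on each copy of $D$ in
$G\times_HD$. Let $Y$ be obtained from this sort by identifying the points that
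have the same stabilizer in $N_1$. By Lemma~\ref{lemma.synchro}, this merges the
synchronized copies bijectively, and $N_1^Y$ is dense in the product of the
symmetric groups of its orbits. Being closed, it is the whole product. The set
$Z$ of these orbits is a quotient of $I$. Hence $I\sqcup Z$ is a finite layer
over $M$, and $Y$ is a free layer over $M\sqcup I\sqcup Z$.

Let $N_2$ be the pointwise stabilizer of the new union. It fixes $D$ pointwise.
If $N_2x=Nx$, then $N_1=(N_1)_xN_2$, so $D=N_1w=(N_1)_xw$ is finite. This is
absurd, so the orbit has split.
\end{proof}

\subsection{Base groups and supports}

A disintegrated group need not come with an action of $\Sym(\A)$. The following
substitute is enough.

\begin{definition}
A \textbf{base group} over $\A$ is a closed permutation group $\Sigma$ together
with a continuous surjective homomorphism $\rho\colon\Sigma\to\Sym(\A)$ whose
kernel is compact. We let $\Sigma$ act on $\A$ through $\rho$.
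\end{definition}

In a sort of $\Sym(\A)$, each point has a least finite set of atoms whose
pointwise stabilizer fixes it, called its support. Only finitely many points
have a given support, and a product of two sorts is a sort~\cite{Boj}.

Now let $Y$ be a sort of $\Sigma$. The orbits of $\ker\rho$ on $Y$ are finite,
and they form a sort of $\Sym(\A)$ because $\rho$ is open. It follows that
$\Sigma$ is oligomorphic on $Y$. The \textbf{support} $\supp y$ of a point is
defined as that of its $\ker\rho$-orbit. Since infinite symmetric groups have no
proper subgroup of finite index, for every finite $T\subseteq\A$ we have
\begin{equation}
\label{equation.support}
\supp y\subseteq T\iff\text{the orbit }\Sigma_{(T)}\,y\text{ is finite}.
\end{equation}
The \textbf{dimension} of $Y$ is the largest size of a support. We use the
finite sets
\[
Y(T)=\{y\in Y:\supp y\subseteq T\},\qquad Y[T]=\{y\in Y:\supp y=T\}.
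\]
For a finite $B\subseteq\A$, the group $\Sigma_{(B)}$ is a base group over
$\A\setminus B$, for which the support of $y$ is $\supp y\setminus B$.

We say that $G$ \textbf{contains} $\Sigma$ if a continuous homomorphism
$\Sigma\to G$ is given which makes $X$ a sort of $\Sigma$. All sorts of $G$ are
then sorts of $\Sigma$, and we do not distinguish $\Sigma$ from its images.

\begin{proposition}
\label{proposition.base}
Every disintegrated group contains a base group.
\end{proposition}

\begin{proof}
Take a nested system. We construct base groups
$\Sigma_\mu\le\Sym(\A\sqcup M_\mu)$ which have finitely many orbits and induce
subgroups of $G^{M_\mu}$. Start with $\Sigma_0=\Sym(\A)$.

If $Y_\mu$ is free, choose bijections between its cells and $\A$, so that
$Y_\mu=Z\times\A$. Let $s\in\Sigma_{\mu-1}$ act by $s(z,a)=(sz,sa)$. The
resulting permutation of $M_\mu$ is in $G^{M_\mu}$, because the kernel is the
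full product.

If $Y_\mu$ is finite with kernel $K$, let $\Sigma_\mu$ consist of all
permutations which restrict both to an element of $\Sigma_{\mu-1}$ and to an
element of $G^{M_\mu}$. This group is closed, and it maps onto $\Sigma_{\mu-1}$
with compact kernel $K$. So it is a base group. By Fact~\ref{fact.embedded}, the
$K$-orbits on $Y_\mu$ form a sort of $G^{M_{\mu-1}}$, hence of $\Sigma_{\mu-1}$.
Thus $\Sigma_\mu$ has finitely many orbits.
\end{proof}

\section{The case of a single finite layer}
\label{section.single}

In this section, $\Sigma$ is a base group and $Y$ is a sort of $\Sigma$ of
dimension at most $j$. We describe the possible kernels on $Y$. The result is
stated first; its proof rests on the two subsections that follow.

\subsection{Admissible groups}

\begin{definition}
A subgroup of $\Sym(Y)$ is \textbf{admissible} if it is closed, is normalized by
$\Sigma$, and preserves the support of every point.
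\end{definition}

An admissible group has finite orbits, so it is compact. If $G$ contains
$\Sigma$, then the kernel of a finite layer is admissible. Indeed, its orbits
form a $\Sigma$-invariant partition into finite sets, and
by~\eqref{equation.support} the support is constant on each of them. Its closed
subgroups normalized by $\Sigma$ are admissible too.

\begin{example}
\label{example.cuts}
Let $\Sigma=\Sym(\A)$ and $Y=\binom{\A}{2}\times\mathbb{Z}/2$. The permutations
\[
(\{a,b\},\varepsilon)\longmapsto(\{a,b\},\varepsilon+f(a)+f(b)),
\qquad f\colon\A\to\mathbb{Z}/2,
\]
form an admissible group $K$. Consider the fibers above the edges of a long
cycle, and flip exactly one of them. This map does not extend to an element of
$K$, but it does as soon as any one fiber is omitted. So membership in $K$
cannot be tested on small subsets of an arbitrary set. The next theorem says
that it can be tested on the sets $Y(E)$.
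\end{example}

\begin{theorem}
\label{theorem.admissible}
Let $K$ be admissible. A permutation of $Y$ belongs to $K$ provided that, for
every set $E$ of $j(j+1)$ atoms, it agrees on $Y(E)$ with an element of $K$. In
particular, there are finitely many admissible groups on $Y$.
\end{theorem}

\subsection{Lifting permutations of the atoms}

\begin{lemma}
\label{lemma.ladder}
\begin{enumerate}
\item If $T\subseteq\A$ is finite and $F\subseteq Y(T)$, then
$\Sigma_{(T)}\cap\Sigma_{(F)}$ induces $\Sym(\A\setminus T)$. It is thus a base
group over $\A\setminus T$.
\item Each transposition $(a\ b)$ of atoms has a lift in $\Sigma$ which fixes
every point of $Y$ whose support avoids $\{a,b\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The subgroup in (1) is open and has finite index in $\Sigma_{(T)}$, which gives
the claim. By (1), any finite set of points whose supports avoid $\{a,b\}$ is
fixed by some lift of $(a\ b)$. The lifts form a compact set, and (2) follows.
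\end{proof}

\subsection{Stabilization of towers}

Assume $j\ge1$, fix a set $B$ of $j$ atoms, and put
\[
Y^-=\{y\in Y:|\supp y\setminus B|<j\}.
\]
This is a sort of $\Sigma_{(B)}$, of dimension at most $j-1$. Its complement is
the union of the sets $Y[T]$, where $T$ runs over the $j$-subsets of
$\A\setminus B$. For such a $T$, put
\[
W_T=Y^-\cap Y(T\cup B)=Y(T\cup B)\setminus Y[T].
\]

\begin{proposition}
\label{proposition.tower}
Let $K$ be admissible, and let $\kappa\in K$ fix $W_T$ pointwise. Then the
permutation equal to $\kappa$ on $Y[T]$ and to the identity elsewhere is in $K$.
\end{proposition}

For $j=1$, this says that fixing one block constrains another block as much as
fixing all the remaining ones. That is the equality $H_1=H_2=\cdots$
of~\cite{FT}.

\begin{proof}
Write $T=\{a_1,\dots,a_j\}$ and $B=\{b_1,\dots,b_j\}$. Let $\tau_i$ be a lift of
$(a_i\ b_i)$ as in Lemma~\ref{lemma.ladder}. Define elements of $K$ by
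\[
\kappa_0=\kappa,\qquad
\kappa_i=\kappa_{i-1}\,\tau_i^{-1}\kappa_{i-1}^{-1}\tau_i .
\]
We check by induction on $i$ that:
\begin{itemize}
\item[(a)] $\kappa_i$ fixes each $y\in Y(T\cup B)$ whose support contains some
$b_l$ with $l>i$;
\item[(b)] $\kappa_i$ agrees with $\kappa$ on $Y[T]$;
\item[(c)] $\kappa_i$ fixes each $y\in Y$ whose support avoids $\{a_l,b_l\}$ for
some $l\le i$.
\end{itemize}
For $i=0$, item (a) is the hypothesis and the others are trivial. Let $i\ge1$.
In (a), and in (c) with $l<i$, both $y$ and $\tau_iy$ are fixed by
$\kappa_{i-1}$, so $y$ is fixed by $\kappa_i$. In (c) with $l=i$, the points $y$
and $\kappa_{i-1}^{-1}y$ have the same support, so $\tau_i$ fixes both, and
again $\kappa_iy=y$. For (b), take $y\in Y[T]$. The support of $\tau_iy$ lies in
$T\cup B$ and contains $b_i$, so $\kappa_{i-1}$ fixes $\tau_iy$ by (a). Hence
$\kappa_iy=\kappa_{i-1}y=\kappa y$.

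By (c), the support of a point moved by $\kappa_j$ meets each of the $j$ pairs
$\{a_l,b_l\}$. Having at most $j$ elements, it either equals $T$ or meets $B$.

Let $F\subseteq Y$ be finite. By Lemma~\ref{lemma.ladder}, some
$\sigma\in\Sigma$ fixes $T$ and $Y[T]$ pointwise and moves $B$ off the supports
of the points of $F$. Then $\sigma\kappa_j\sigma^{-1}\in K$ agrees with $\kappa$
on $Y[T]$ and fixes $F\setminus Y[T]$ pointwise. We conclude because $K$ is
closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem.admissible}]
We use induction on $j$, for all base groups at once. If $j=0$, then
$Y=Y(\varnothing)$ and there is nothing to prove. Let $j\ge1$, and let $\theta$
satisfy the hypothesis. It preserves supports.

The group induced by $K$ on $Y^-$ is compact, hence admissible for
$\Sigma_{(B)}$. Since $j+(j-1)j\le j(j+1)$, the induction hypothesis shows that
$\theta$ agrees on $Y^-$ with an element of $K$. So we may assume that $\theta$
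fixes $Y^-$ pointwise. As $2j\le j(j+1)$, on each $Y(T\cup B)$ it agrees with an
element of $K$, which fixes $W_T$. By Proposition~\ref{proposition.tower}, the
restriction of $\theta$ to each $Y[T]$, extended by the identity, is in $K$. The
permutation $\theta$ is a limit of products of these, so $\theta\in K$.

Finally, $\Sigma$ is transitive on the sets $E$ of size $j(j+1)$. Hence $K$ is
determined by the group it induces on a single finite set $Y(E)$.
\end{proof}

\section{Finite descriptions in the general case}
\label{section.general}

Let $G\le\Sym(X)$ be a disintegrated group, with a nested system
$Y_1,\dots,Y_h$. We first bound the open subgroups above a base group, and
deduce that $G$ is singled out by finitely many of its orbits. We then cut the
finite layers into independent pieces, in preparation for the algorithm.

\subsection{Open subgroups}

\begin{lemma}
\label{lemma.open}
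Assume that $G$ contains a base group $\Sigma$. For each $\mu$, only finitely
many open subgroups of $G^{M_\mu}$ contain $\Sigma$. Consequently, there is a
finite $W\subseteq M_\mu$ whose pointwise stabilizer lies in all of them.
\end{lemma}

\begin{proof}
We use induction on $\mu$, the case $\mu=0$ being trivial. Let $K$ be the kernel
of $Y_\mu$, viewed as the kernel of $G^{M_\mu}\to G^{M_{\mu-1}}$. Let $L$ be an
open subgroup containing $\Sigma$.

We first show that there are finitely many possibilities for $L\cap K$. If the
layer is finite, $L\cap K$ is admissible and Theorem~\ref{theorem.admissible}
applies. Assume that it is free. Then $L\cap K$ contains $K_{(F)}$ for some
finite $F\subseteq Y_\mu$. Two such groups $K_{(F)}$ and $K_{(F')}$ generate a
dense subgroup of $K_{(F\cap F')}$, so there is a least such $F$. It is
$\Sigma$-invariant, hence contained in the finite set $Y_\mu(\varnothing)$
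by~\eqref{equation.support}. Thus $L\cap K$ contains the pointwise stabilizer of
$Y_\mu(\varnothing)$ in $K$. That stabilizer has finitely many overgroups in
$K$, because only finitely many cells are involved, and a finite product of
symmetric groups is oligomorphic.

Now fix one such subgroup $L_0$, and consider those $L$ with
$L\cap K=L_0\cap K$. The group $L\cap L_0$ contains $L_0\cap K$, so it is the
preimage in $L_0$ of its image in $G^{M_{\mu-1}}$. This image is open by
Fact~\ref{fact.embedded}, and it contains $\Sigma$. By induction, there are
finitely many possibilities for $L\cap L_0$. Each of them is open, and so has
finitely many overgroups $L$.
\end{proof}

\subsection{Determination by finitely many orbits}

\begin{theorem}
\label{theorem.isolated}
Assume that $G$ contains a base group $\Sigma$. There is an integer $k$ with the
following property: every disintegrated group $G'\le\Sym(X)$ which contains the
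image of $\Sigma$, and has the same orbits as $G$ on $X^k$, is equal to $G$.
\end{theorem}

\begin{proof}
Let $\widehat G$ be the group of all permutations of $X$ which preserve each
$G$-orbit on $X^k$. It contains $G$ and $G'$. Each orbit of $M_h$ is a quotient
of an orbit on some $X^n$. So, given $t$, we can take $k$ large enough that the
action of $G$ on $M_h$ extends to $\widehat G$, and that the three groups have
the same orbits on $t$-tuples of $M_h$. Below we impose finitely many lower
bounds on $t$, none of which depends on $G'$.

For a given $\mu$, write $M=M_{\mu-1}$ and $Y=Y_\mu$. Let $K$ be the kernel of
this layer and $j$ its dimension.

\emph{Step 1: $\widehat G=G$.} By induction on $\mu$, it is enough to show that
an element $\theta\in\widehat G$ which fixes $M$ pointwise acts on $Y$ as an
element of $K$. If the layer is free and $t\ge2$, then $\theta$ commutes with
$\pi$. It thus stabilizes every cell, and we are done.

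If the layer is finite, take $F=Y(E)$ with $|E|=j(j+1)$, and take $U\subseteq M$
as in Fact~\ref{fact.embedded}. These sets $F$ are all conjugate under $\Sigma$,
so we may require $t\ge|F|+|U|$ for all of them. Then $\theta$ agrees on
$F\cup U$ with an element of $G$. That element fixes $U$, so it agrees on $F$
with an element of $K$. Theorem~\ref{theorem.admissible} concludes.

\emph{Step 2: $G'=G$.} We now know that $G'\le G$. Assume by induction that $G'$
and $G$ induce the same group on $M$. Let $K'\le K$ be the group induced on $Y$
by $G'_{(M)}$. It is closed and normalized by $\Sigma$, and we must prove that
$K'=K$.

We claim that, for a finite $F\subseteq Y$ chosen in advance and $t$ large
enough, every $\kappa\in K$ agrees on $F$ with an element of $K'$. By
Lemma~\ref{lemma.ladder}, some open subgroup $\Sigma'$ of $\Sigma$ is a base
group and fixes $F$ pointwise. Apply Lemma~\ref{lemma.open} to $G$ and $\Sigma'$
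to get a finite $W\subseteq M$, and require $t\ge|F|+|W|$. Then some $g\in G'$
fixes $W$ and agrees with $\kappa$ on $F$. The group induced on $M$ by
$G'_{(F)}$ is open in $G^M$, by Fact~\ref{fact.embedded} for $G'$, and it
contains $\Sigma'$. It therefore contains the restriction of $g$. Pick
$l\in G'_{(F)}$ agreeing with $g$ on $M$. Then $gl^{-1}$ fixes $M$ pointwise and
agrees with $\kappa$ on $F$, as claimed. By conjugation, the claim also holds
for the translates of $F$ under $\Sigma$.

If the layer is finite, take $F=Y(E)$ with $|E|=j(j+1)$. Then
Theorem~\ref{theorem.admissible}, applied to $K'$, gives $K\le K'$.

If it is free, take $F$ containing a translate of every pair of points of $Y$.
Then $K'$ is $2$-transitive on each cell, and transitive on the product of any
two distinct cells. By Lemma~\ref{lemma.twotransitive}, the stabilizer in $G'$
of a cell $D$ induces $\Sym(D)$. The group induced on $D$ by $K'$ is nontrivial
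and normal in it. It is also closed, by Fact~\ref{fact.embedded} applied to that
stabilizer, so it equals $\Sym(D)$. Transitivity on products excludes an
equivariant bijection between two cells. By Lemma~\ref{lemma.synchro}, $K'$ is
dense in $K$, and hence equal to it.
\end{proof}

\subsection{Cutting a finite layer into independent pieces}

In this subsection the base group is $S=\Sym(\A)$ itself.

\begin{proposition}
\label{proposition.pieces}
Assume that $G$ contains $S$, and let $Y$ be a finite layer over $M$. There are
a chain $M=P_0\subseteq\dots\subseteq P_m=M\sqcup Y$, a partition of each
$P_{i+1}\setminus P_i$ into finite \textbf{pieces} $Q$, and for each such piece
a finite set $V(Q)\subseteq P_i$, such that:
\begin{enumerate}
\item all these data are invariant under $S_{(E)}$, for some finite
$E\subseteq\A$;
\item every $g\in G_{(V(Q))}$ stabilizes $Q$, and agrees on $Q$ with an element
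of $G$ which fixes $P_{i+1}\setminus Q$ pointwise.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K$ be the kernel and $j$ the dimension of $Y$. Put $Y^j=Y$ and
$C_j=\varnothing$. For $i=j,\dots,1$, obtain $C_{i-1}$ by adding $i$ new atoms
to $C_i$, and put
\[
Y^{i-1}=\{y\in Y^i:|\supp y\setminus C_{i-1}|<i\}.
\]
Then $Y^i$ is a sort of $S_{(C_i)}$ of dimension at most $i$, on which $K$
induces an admissible group. Set $P_{i+1}=M\sqcup Y^i$ for $0\le i\le j$.

For $i\ge1$, the pieces of $Y^i\setminus Y^{i-1}$ are the nonempty sets
\[
Q=\{y\in Y^i:\supp y\setminus C_i=T\},
\]
where $T$ is an $i$-subset of $\A\setminus C_{i-1}$. We attach to $Q$ the set
$W=Y^{i-1}\cap Y(T\cup C_{i-1})$. The finite set $Y^0$, if nonempty, is a single
piece, with $T=W=\varnothing$. In all cases, an element of $K$ fixing $W$
pointwise stabilizes $Q$, and agrees on $Q$ with an element of $K$ which fixes
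$Y^i\setminus Q$ pointwise. For $i\ge1$ this is
Proposition~\ref{proposition.tower}, and for $i=0$ it is trivial.

Apply Fact~\ref{fact.embedded} to $F=W\cup Q$, to get a finite $U\subseteq M$.
The group $S_{(T\cup C_0)}$ fixes $F$ pointwise, so any translate of $U$ under
this group serves equally well. Moreover, the pieces fall into finitely many
orbits under $S_{(C_0)}$. Hence, if $E\supseteq C_0$ is a large enough finite
set, we can take $U=M(T\cup E)$ for every piece. Put $V(Q)=W\cup M(T\cup E)$. An
element of $G_{(V(Q))}$ agrees on $W\cup Q$ with an element of $K$, and (2)
follows.
\end{proof}

\section{Resolution of the two problems}
\label{section.resolution}

\subsection{Finitely many reducts}

\begin{proof}[Proof of Theorem~\ref{theorem.thomas}]
Let $\Gamma\le\Sym(X)$ be disintegrated, and suppose that $G_1,G_2,\dots$ are
distinct closed supergroups of it. For each $k$, their orbits on $X^k$ are
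unions of the finitely many orbits of $\Gamma$. Passing to a subsequence, we may
assume that, for each $k$, the orbit equivalence of $G_n$ on $X^k$ is eventually
equal to a fixed relation $\approx_k$.

Let $G$ be the group of permutations preserving every class of every
$\approx_k$. It is a closed supergroup of $\Gamma$. If $\bar x\approx_k\bar x'$
and $y\in X$, then there is a $y'$ with $\bar xy\approx_{k+1}\bar x'y'$, because
this holds for the orbits of $G_n$ when $n$ is large. By back-and-forth, the
classes of $\approx_k$ are exactly the orbits of $G$ on $X^k$.

All these groups are disintegrated, and they contain the base group that
Proposition~\ref{proposition.base} provides for $\Gamma$. By
Theorem~\ref{theorem.isolated}, $G_n=G$ for all large $n$, a contradiction. The
last sentence of the theorem follows from Example~\ref{example.homogeneous}.
\end{proof}

\begin{corollary}
\label{corollary.sharp}
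Let $\bA$ be countable, $\omega$-categorical and $\omega$-stable. Then every
structure interpretable in $\bA$ with parameters has finitely many reducts if
and only if $\bA$ interprets no infinite group.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{theorem.thomas}. Conversely, an infinite group
interpreted in $\bA$ has bounded exponent, and has a definable abelian subgroup
of finite index~\cite{BCM}. For some prime $p$, the elements of this subgroup of
order dividing $p$ form an infinite vector space over $\mathbb{F}_p$. With a
nonzero constant, such a space has infinitely many reducts~\cite{BCS}.
\end{proof}

\subsection{Certificates of isomorphism}

Let $\bA$ and $\bB$ be definable structures with domains $X$ and $X'$, in the
same signature, with arities at most $r$. An isomorphism between them may not be
definable, but the set of restrictions of all isomorphisms to $k$ points is. We
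now list conditions on such a set which can be checked, and which force an
isomorphism to exist.

\begin{definition}
\label{definition.certificate}
A \textbf{certificate} for $(\bA,\bB)$ consists of the following definable data.
First come sets $Y_1,\dots,Y_h=X$ and $Y'_1,\dots,Y'_h=X'$, with partial
disjoint unions $M_\mu$ and $M'_\mu$, and integers
$k=t_0\ge t_1\ge\dots\ge t_h\ge\max(r,2)$. Next comes a set $\cF$ of injective
partial maps $M_h\to M'_h$, each defined on at most $k$ points. It contains the
empty map and is closed under restriction. Its members send each $Y_\mu$ into
$Y'_\mu$, and restrict on $X$ to partial isomorphisms from $\bA$ to $\bB$.
Finally, each $\mu$ is declared free or finite.

\emph{If $\mu$ is free}, then $t_{\mu-1}\ge2t_\mu$. We are given sets
$Z\subseteq M_{\mu-1}$ and $Z'\subseteq M'_{\mu-1}$, and surjections
$\pi\colon Y_\mu\to Z$ and $\pi'\colon Y'_\mu\to Z'$ with infinite fibers. We
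require:
\begin{itemize}
\item[(A1)] for $p\in\cF$ and $y$ in its domain, $p(y)\in Z'$ if and only if
$y\in Z$;
\item[(A2)] if $p\in\cF$ has its domain in $M_{\mu-1}$, and $q$ is an injective
partial map $Y_\mu\to Y'_\mu$ with $\pi'q=p\pi$ on its domain, then
$p\cup q\in\cF$ as soon as it is defined on at most $k$ points.
\end{itemize}

\emph{If $\mu$ is finite}, we are given a chain
$M_{\mu-1}=P_0\subseteq\dots\subseteq P_m=M_\mu$, a partition of each
$P_{i+1}\setminus P_i$ into pieces $Q$, and sets $V(Q)\subseteq P_i$. We are
also given integers $v,s_0,\dots,s_m$ with
\[
1\le v<t_\mu,\quad |Q|+|V(Q)|\le v,\quad s_0=t_{\mu-1},\quad
s_i\ge v\,s_{i+1},\quad s_m=t_\mu .
\]
We require:
\begin{itemize}
\item[(B1)] each member of $\cF$ with domain $V(Q)$ extends to a member with
domain $V(Q)\cup Q$;
\item[(B2)] let $Q_1,\dots,Q_l$ be distinct pieces of $P_{i+1}\setminus P_i$,
and let $F\subseteq P_i$ contain all the $V(Q_a)$; if a map $p$ has domain
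$F\cup Q_1\cup\dots\cup Q_l$, of size at most $k$, and its restrictions to $F$
and to each $V(Q_a)\cup Q_a$ are in $\cF$, then $p\in\cF$;
\item[(B3)] for each $y'\in Y'_\mu$ there are sets $U'\subseteq M'_{\mu-1}$ and
$O'\subseteq Y'_\mu$, of size at most $v$ and with $y'\in O'$, with the
following property: for each $p\in\cF$ with image $U'$, there is a set
$O\subseteq Y_\mu$ with $|O|=|O'|$, such that every member of $\cF$ extending
$p$ sends into $O'$ the points of $O$ where it is defined.
\end{itemize}
\end{definition}

\begin{proposition}
\label{proposition.certificate}
The structures $\bA$ and $\bB$ are isomorphic if and only if $(\bA,\bB)$ has a
certificate.
\end{proposition}

We prove the two directions separately.

\begin{proof}[Proof that a certificate yields an isomorphism]
Call a partial map \textbf{$t$-good} if all its restrictions to at most $t$
points are in $\cF$. For $t\ge2$, such a map is injective. Starting from the
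empty map, we extend a $t_{\mu-1}$-good bijection
$p\colon M_{\mu-1}\to M'_{\mu-1}$ to a $t_\mu$-good bijection $M_\mu\to M'_\mu$.
As $t_h\ge r$, the last of these maps restricts to an isomorphism $\bA\to\bB$.

Let $\mu$ be free. By (A1), $p(Z)=Z'$. Extend $p$ by arbitrary bijections
$\pi^{-1}(z)\to\pi'^{-1}(pz)$ between these countably infinite sets. Given at
most $t_\mu$ points, add to them the images under $\pi$ of those in $Y_\mu$.
This leaves at most $t_{\mu-1}$ points, and (A2) shows that the restriction to
them is in $\cF$.

Let $\mu$ be finite, and suppose that $p$ has been extended to an $s_i$-good map
on $P_i$. Using (B1), extend it to each piece $Q$ of $P_{i+1}\setminus P_i$ so
that its restriction to $V(Q)\cup Q$ is in $\cF$. Given at most $s_{i+1}$
points, add to them the sets $V(Q)\cup Q$ for the pieces $Q$ of
$P_{i+1}\setminus P_i$ that they meet. This leaves at most $s_i$ points, and
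(B2) shows that the extension is $s_{i+1}$-good. After $m$ steps we have a
$t_\mu$-good map on $M_\mu$.

To see that it is onto, take $y'\in Y'_\mu$ and $U',O'$ as in (B3). Apply that
condition to the restriction of $p$ to $p^{-1}(U')$. Since $v<t_\mu$, our map
sends the resulting set $O$ into $O'$. It is injective and $|O|=|O'|$, so $y'$
is in its image.
\end{proof}

\begin{proof}[Proof that an isomorphism yields a certificate]
Remove from $\A$ the parameters used to define $\bA$ and $\bB$, and let $S$ be
the symmetric group of the remaining atoms. Then $G=\Aut(\bA)$ and
$G'=\Aut(\bB)$ are disintegrated and contain $S$. Every sort of $S$ is
isomorphic to a definable set. On such sets, every relation invariant under some
$S_{(E)}$, with $E$ finite, is definable.

Let $\theta\colon\bA\to\bB$ be an isomorphism. Take a nested system
$Y_1,\dots,Y_h$ for $G$. Transport it along $\theta$ to a nested system
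$Y'_1,\dots,Y'_h$ for $G'$, together with the maps $\pi$ of the free layers.
Thus $\theta$ extends to a bijection $M_h\to M'_h$ which conjugates $G$ to $G'$.
Both systems consist of sorts of $S$, and the maps $\pi$ and $\pi'$ are
$S$-equivariant, so all of them are definable.

For the finite layers, take the data of Proposition~\ref{proposition.pieces}.
For $y$ in a finite layer $Y_\mu$, Fact~\ref{fact.embedded} gives a finite
$U\subseteq M_{\mu-1}$ such that $G_{(U)}y$ is finite. To $y'=\theta y$ we
attach $U'=\theta U$ and $O'=\theta(G_{(U)}y)$. As there are finitely many
orbits, we may assume that one integer $v$ bounds the sizes of all these sets
and all the numbers $|Q|+|V(Q)|$. Choose the other integers from the last layer
to the first, so that the required inequalities hold.

Let $\cF$ be the set of restrictions, to at most $k$ points, of the maps
$\theta g$ with $g\in G$. It is invariant under composition with $G$ on one side
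and with $G'$ on the other. In particular it is $S$-invariant, and so definable.
The general requirements on $\cF$ are clear, as are (A1) and (B1).

For (A2), let $p$ be a restriction of $\theta g$. Then $(\theta g)^{-1}q$ is a
finite partial injection which preserves cells. It extends to an element $n$ of
$G_{(M_{\mu-1})}$, and $\theta gn$ extends $p\cup q$.

For (B2), let $p$ agree with $\theta g$ on $F$, and with $\theta gg_a$ on
$V(Q_a)\cup Q_a$. Then $g_a$ fixes $V(Q_a)$ pointwise. By
Proposition~\ref{proposition.pieces}, some $h_a\in G$ agrees with $g_a$ on $Q_a$
and fixes $P_{i+1}\setminus Q_a$ pointwise. The map $\theta gh_1\cdots h_l$
extends $p$.

For (B3), let $p$ be a restriction of $\theta g$ with image $U'$, and put
$O=(\theta g)^{-1}O'$. If $\theta g_1$ also extends $p$, then
$\theta g_1(\theta g)^{-1}$ belongs to $G'_{(U')}$. This group stabilizes $O'$,
so $\theta g_1$ maps $O$ onto $O'$.
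\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of Theorem~\ref{theorem.iso}]
The first-order theory of $(\A,=)$ with constants is decidable. Hence so is the
truth of a first-order statement about given definable sets and relations.

A candidate certificate is a finite list of formulas and integers: members of
$\cF$ are coded by tuples of at most $k$ pairs, and the pieces and the sets
$V(Q)$ by binary relations. Once the integers are fixed, every condition in
Definition~\ref{definition.certificate} is a first-order statement, except that
the fibers of $\pi$ and $\pi'$ be infinite. This last condition is decidable
too. There are finitely many fibers up to permutations fixing the parameters,
and a set defined over a finite set $C$ of atoms is infinite exactly when one of
its points is moved by $\Sym(\A)_{(C)}$. So we can recognize certificates.

Now search in parallel for a certificate, and for a first-order sentence which
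is true in $\bA$ and false in $\bB$. If the structures are isomorphic, only the
first search succeeds, by Proposition~\ref{proposition.certificate}. If they are
not, then the first search fails. The second one succeeds, because each
structure is finite or countable and $\omega$-categorical.
\end{proof}

\begin{corollary}
\label{corollary.definability}
Given a definable structure $\bA$ with domain $X$ and an integer $n$, one can
compute the orbits of $\Aut(\bA)$ on $X^n$. One can decide whether a given
definable relation on $X$ is first-order definable in $\bA$ without parameters.
\end{corollary}

\begin{proof}
Let $C$ be the set of atoms occurring as parameters in the input. List the
finitely many orbits of $\Sym(\A)_{(C)}$ on $X^n$, with a representative of
each. Two representatives lie in the same orbit of $\Aut(\bA)$ if and only if
the two expansions of $\bA$ naming their entries by unary predicates are
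isomorphic. Theorem~\ref{theorem.iso} decides this. By the Ryll-Nardzewski
theorem, a relation is first-order definable in $\bA$ exactly when it is a union
of orbits of $\Aut(\bA)$.
\end{proof}

\end{document}
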